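\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remarks}{Remarks}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\pl}{\Delta_p}
\newcommand{\sm}{\setminus}
\newcommand{\pd}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\Large Radial symmetry and asymptotic behavior for $p$-Laplacian Emden--Fowler equations with an isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the isolated singularities, at the origin and at infinity, of positive solutions of
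\[
-\pl(u)=u^q \qquad\mbox{in } X\subset\R^d,
\]
where $1<p<d$ and $\frac{d(p-1)}{d-p}<q\le\frac{dp}{d-p}-1$. This extends the theorems of Gidas--Spruck and Caffarelli--Gidas--Spruck to the $p$-Laplacian, with no assumption on the growth, energy or critical set of the solution. For the critical exponent, every singular solution in $\R^d\sm\{0\}$ is a radial Fowler solution, and every nonremovable singularity is asymptotic to one. For singularities of Fuchsian type the classification holds for $q$ below the critical exponent of dimension $d-1$, and this threshold is optimal. The main tool is a symmetry theorem for slowly decaying solutions, whose proof uses neither the Kelvin transform nor the strong comparison principle.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $1<p<d$, and let $\pl(u):=\diver(|\nabla u|^{p-2}\nabla u)$ be the $p$-Laplacian in $\R^d$. A positive $p$-harmonic function in a punctured ball either extends across the puncture or is asymptotic to a multiple of the {\bf fundamental solution}
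\[
\Gamma(x):=|x|^{-\alpha},\qquad \alpha:=\frac{d-p}{p-1}
\]
\cite{KV,Ser2}. In particular, it is asymptotically radial. For $p=2$ this isotropy persists in the presence of a source term $u^q$, with $q$ up to and including the critical exponent, by the theorems of Gidas and Spruck \cite{GS} and of Caffarelli, Gidas and Spruck \cite{CGS}.

Here we prove these two theorems for all $1<p<d$. We consider positive solutions of
\begin{equation}\label{eq:1}
-\pl(u)=u^q\qquad\mbox{in } X,
\end{equation}
where $X$ is a {\bf punctured neighborhood of $\zeta$}: either $\zeta=0$ and $X$ is a punctured ball, or $\zeta=\infty$ and $X$ is the exterior of a ball. Three exponents play a role:
\[
q_1:=\frac{d(p-1)}{d-p},\qquad q_2:=\frac{dp}{d-p}-1,\qquad q_3:=\frac{(d-1)p}{d-1-p}-1,
\]
with $q_3:=\infty$ if $p\ge d-1$. {\bf We always assume that $q>q_1$}, and we put
\begin{equation}\label{eq:const}
\theta:=\frac{p}{q+1-p}\in(0,\alpha),\qquad \kappa:=(p-1)(\alpha-\theta),\qquad L:=(\kappa\theta^{p-1})^{\frac1{q+1-p}}.
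\end{equation}
Then $L|x|^{-\theta}$ solves \eqref{eq:1} in $\R^d\sm\{0\}$.

Equation \eqref{eq:1} has the form $-\pl(u)+Vu^{p-1}=0$ with $V=-u^{q+1-p}$. Fraas and Pinchover \cite{FP} studied such equations by a dilatation process, under the Fuchsian condition $|x|^p|V(x)|\le C$ (see \cite{GP,Hou} for later developments). They showed that positive solutions are asymptotically radial when $V$ is radial. In \eqref{eq:1}, however, the potential is not known in advance to be either Fuchsian or asymptotically radial.

\begin{definition}\label{def:1}
Let $u$ be a positive solution of \eqref{eq:1}.

1. The singularity of $u$ at $\zeta$ is {\bf Fuchsian} if $u(x)\le C|x|^{-\theta}$ near $\zeta$. This is the Fuchsian condition for $V=-u^{q+1-p}$.

2. The singularity is {\bf trivial} if either $\zeta=0$ and $u$ extends to a positive solution across the origin, or $\zeta=\infty$ and $u/\Gamma$ has a positive finite limit at infinity.

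3. For $q=q_2$, a {\bf Fowler solution} is a solution in $\R^d\sm\{0\}$ of the form $|x|^{-\theta}\omega(\log|x|)$, where $\omega$ is positive and periodic, possibly constant.
\end{definition}

For $p=2$, besides \cite{GS,CGS}, we mention the refined asymptotics of Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS}, and the results of Bidaut-V\'eron and V\'eron \cite{BVV} and Zou \cite{Zou} for $q_2<q<q_3$. For $p\ne2$, radial solutions were analyzed by Guedda and V\'eron \cite{GV} and Bidaut-V\'eron \cite{BV}. Serrin and Zou \cite{SZ} proved that all singularities are Fuchsian when $q<q_2$. Lin and Ma \cite{LM} obtained a rigidity theorem for homogeneous solutions, answering a question of V\'eron (see \cite{Veron}). Singular solutions of Dirichlet problems in bounded domains are treated in \cite{EMS}. Entire solutions of the critical equation were classified in \cite{Sc,Vet} when the energy is finite, in \cite{CMR,Ou} under restrictions on $p$ or on the growth, and recently by Zhang \cite{Zhang} for all $1<p<d$.

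To our knowledge, the asymptotic behavior of general singular solutions has remained open for $p\neq 2$ and $q>q_1$, even under the Fuchsian bound. The proofs for $p=2$ rest either on a monotone energy, which makes blow-up limits homogeneous, or on moving planes after a Kelvin transform. Neither tool is available for $p\ne2$. Our main result is the following.

\begin{theorem}\label{thm:local}
Let $u$ be a positive solution of \eqref{eq:1} in a punctured neighborhood of $\zeta\in\{0,\infty\}$. Assume that $q_1<q\le q_2$, or that $q_2<q<q_3$ and the singularity is Fuchsian. If the singularity is not trivial, then the following hold.
\begin{enumerate}
\item[(i)] If $q\ne q_2$, then $\displaystyle\lim_{x\to\zeta}|x|^\theta u(x)=L$.
\item[(ii)] If $q=q_2$, then there are a Fowler solution $w$ and $\delta>0$ such that
\[
u(x)=w(x)\big(1+O(e^{-\delta|\log|x||})\big)\qquad\mbox{as } x\to\zeta .
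\]
\end{enumerate}
\end{theorem}

The corresponding global statement is a Liouville-type theorem.

\begin{theorem}\label{thm:global}
Let $q_1<q\le q_2$, and let $u$ be a positive solution of \eqref{eq:1} in $\R^d\sm\{0\}$ whose singularity at the origin is not removable. Then $u$ is radial. If $q=q_2$, then $u$ is a Fowler solution. If $q<q_2$, then either $u=L|x|^{-\theta}$, or $u$ is asymptotic to $L|x|^{-\theta}$ at the origin and to a positive multiple of $\Gamma$ at infinity.
\end{theorem}

Both theorems depend on a symmetry result for general nonlinearities.

\begin{theorem}\label{thm:sym}
Let $f:(0,\infty)\to(0,\infty)$ be nondecreasing and locally Lipschitz. Let $u:\R^d\to(0,\infty]$ be continuous and finite except possibly at the origin, and let $u$ solve $-\pl(u)=f(u)$ in $\{u<\infty\}$. Assume that
\begin{equation}\label{eq:decay}
u(x)=o(|x|^{-\gamma})\quad\mbox{as } x\to\infty,\qquad \gamma:=\max\Big\{0,\frac{d-1-p}{p}\Big\}.
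\end{equation}
Then $u(x)=\phi(|x-c|)$ for some $c\in\R^d$, where $\phi'<0$ on $(0,\infty)$. If $u(0)=\infty$, then $c=0$.
\end{theorem}

\begin{remarks}\label{rem:1}
(1) The exponent $q_3$ in Theorem~\ref{thm:local} cannot be increased, and when $\gamma>0$ the exponent $\gamma$ in \eqref{eq:decay} cannot be decreased. See Example~\ref{ex:sharp}.

(2) Condition \eqref{eq:decay} allows infinite energy near infinity, and no smallness of $|x|^pf(u)/u^{p-1}$ is required. For $p\ge d-1$, which includes the Laplacian in $\R^3$, it says only that $u\to0$. For entire solutions of \eqref{eq:1} with $q_2<q<q_3$, Theorem~\ref{thm:sym} extends Zou's theorem \cite{Zou} to all $p$, under a hypothesis weaker than the Fuchsian bound.

(3) The strong comparison principle, whose absence is the main difficulty in \cite{FP}, is neither proved nor assumed in this paper. We use only its classical version at noncritical points.
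\end{remarks}

Section~\ref{sec:prelim} collects the known results that we use and describes the method. Theorem~\ref{thm:sym} is proved in Section~\ref{sec:sym} and applied to limits of dilatations in Section~\ref{sec:limit}. In Section~\ref{sec:crit} we show that singularities of the critical equation are Fuchsian, using a lemma on entire solutions from Appendix~\ref{sec:app}. Section~\ref{sec:proofs} completes the proofs of theorems \ref{thm:local} and \ref{thm:global}. Section~\ref{sec:ex} deals with optimality and with Hardy potentials.

\section{Preliminaries and main steps}\label{sec:prelim}

We write $B_r(x)$ and $S_r(x)$ for balls and spheres, and omit the center when it is the origin. We put $p':=p/(p-1)$ and $A[w]:=|\nabla w|^{p-2}\nabla w$. The {\bf flux} of $w$ through $S_r$ is $-\int_{S_r}|\nabla w|^{p-2}\pd_rw$. The notation $g\asymp h$ means that $g/h$ lies between two positive constants.

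A {\bf solution} is a locally bounded weak solution in $W^{1,p}_{\rm loc}$. A {\bf supersolution} of $-\pl(w)=f(w)$ is a positive locally Lipschitz function $w$ for which the distribution $-\pl(w)-f(w)$ is nonnegative. We use the following known facts.

\begin{enumerate}
\item[(P1)] Bounds on $w$ and $\pl(w)$ in a ball give an interior $C^{1,\beta}$ bound on $w$ \cite{Dib,Tol}. By Schauder theory, a solution of $-\pl(w)=f(w)$ is $C^2$ on $\{\nabla w\ne0\}$ if $f$ is locally Lipschitz, and smooth there if $f$ is smooth.

\item[(P2)] Nonnegative solutions of $-\pl(w)+Vw^{p-1}=0$ satisfy the local Harnack inequality, with constants depending on $V$ only through $\|V\|_\infty$. If $w\in W^{1,p}$ and $\pl(w)\in L^s$ with $s>d/p$, then $w$ is locally bounded \cite{Ser1}.

\item[(P3)] The operator $-\pl$ satisfies the weak comparison principle. Two ordered $p$-harmonic functions that touch at a noncritical point coincide near that point \cite{PS}.

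\item[(P4)] If $G$ is positive and $p$-harmonic in $B_r\sm\{0\}$, then either the singularity is removable, or $G/\Gamma$ has a positive finite limit at the origin \cite{KV,Ser2}.

\item[(P5)] A sequence of nonnegative $p$-superharmonic functions $G_j$ in a domain has a subsequence that converges a.e.\ to a function $G$ which is either $p$-superharmonic or identically infinite \cite{KM}. In the first case $-\pl(G_j)\to-\pl(G)$ weakly as Radon measures \cite{TW}. Since $p<d$, a nonnegative $p$-superharmonic function has a $p$-superharmonic extension across an isolated point \cite[Chapter~7]{HKM}.

\item[(P6)] If $q<q_2$, then a positive solution of \eqref{eq:1} in a domain $\Omega\neq\R^d$ satisfies $u(x)\le C\,{\rm dist}(x,\pd\Omega)^{-\theta}$ \cite{SZ}.
\end{enumerate}

\begin{lemma}\label{lem:harm}
Every positive $p$-harmonic function $G$ in $\R^d\sm\{0\}$ has the form $a+b\Gamma$ with $a,b\ge0$.
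\end{lemma}
\begin{proof}
We may assume that $G$ is not constant and, after subtracting a constant, that $\inf G=0$. By Harnack's inequality $G$ is still positive, and its singularity is not removable. Thus $G/\Gamma\to b>0$ at the origin, and the infimum is approached at infinity. By Harnack's inequality again, $\max_{S_{R_j}}G\to0$ for some $R_j\to\infty$. Now compare $G$ with $(1\pm\ve)b\Gamma\pm\ve$ and let $\ve\to0$.
\end{proof}

For a positive solution $u$ of \eqref{eq:1} near $\zeta$ we put
\[
u_R(x):=R^\theta u(Rx),\qquad m(r):=r^\theta\min_{S_r}u .
\]
Each $u_R$ solves \eqref{eq:1}. If the singularity is Fuchsian, then (P1) and (P2) give, near $\zeta$,
\begin{equation}\label{eq:harnack}
u(x)\asymp r^{-\theta}m(r)\quad\mbox{for } r/2\le|x|\le2r,\qquad |\nabla u(x)|\le C\frac{u(x)}{|x|}.
\end{equation}
In this case every sequence $R_j\to\zeta$ has a subsequence along which $u_{R_j}\to w$ in $C^1_{\rm loc}(\R^d\sm\{0\})$. We call $w$ a {\bf limiting dilated solution}. It is zero or positive, and $w\le C|x|^{-\theta}$.

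\begin{lemma}\label{lem:rem}
Let $u$ have a Fuchsian singularity at $0$. If $u=O(|x|^{-\ve})$ for every $\ve>0$, then the singularity is trivial. If the singularity is not trivial, then $u(x)\to\infty$ as $x\to0$.
\end{lemma}
\begin{proof}
In the first case \eqref{eq:harnack} shows that, near the origin, $u\in W^{1,p}$ and $u^q\in L^s$ for all $s<\infty$. A point has zero $p$-capacity, so the equation holds across the origin, and (P2) applies. For the second assertion, comparison with $\min_{S_r}u-\ve\Gamma$ in $B_r\sm\{0\}$ shows that $\min_{S_r}u$ is nonincreasing in $r$. By \eqref{eq:harnack}, $u$ is either bounded or tends to infinity at the origin.
\end{proof}

Estimate (P6) fails for $q=q_2$, because of the translates and dilatations of the entire solution
\begin{equation}\label{eq:bubble}
U(x):=\big(1+\alpha^{-1}d^{-1/(p-1)}|x|^{p'}\big)^{-\theta}.
\end{equation}
Nevertheless, we prove the following in Section~\ref{sec:crit}.

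\begin{theorem}\label{thm:fuchs}
If $q=q_2$, then every positive solution of \eqref{eq:1} in a punctured neighborhood of $\zeta\in\{0,\infty\}$ has a Fuchsian singularity at $\zeta$.
\end{theorem}

As in \cite{FP}, we pass from a global statement to a local one by dilatation. The proof of Theorem~\ref{thm:local} has three steps:
\begin{enumerate}
\item Obtain the Fuchsian bound, so that limiting dilated solutions exist.
\item Show that these are radial, by Theorem~\ref{thm:sym}.
\item Use the radial equation to identify the limit.
\end{enumerate}
The new idea is in the second step. Given a half-space that avoids the singularity, we replace $u$ by its largest minorant that is even about the bounding plane and decreases away from it. This minorant is a supersolution, and its normal stress on the plane equals that of $u$. A balance of forces then shows that it is a solution wherever it strictly decreases. Each plane is treated separately, so no starting position is needed. The resulting property of $u$ (Lemma~\ref{lem:chord}) is Brock's local symmetry, and the argument was suggested by his continuous Steiner symmetrization \cite{Brock}.

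\section{A balancing argument and radial symmetry}\label{sec:sym}

In the first two lemmas $f$ is any nonnegative continuous function on $[0,\infty)$, and $F(s):=\int_0^sf$. Supersolutions refer to the equation $-\pl(w)=f(w)$. The first lemma is standard.

\begin{lemma}\label{lem:paste}
(i) Let $0<v\le w$ be locally Lipschitz in an open set $D$. If $w$ is a supersolution in $D$ and $v$ is a supersolution in $\{v<w\}$, then $v$ is a supersolution in $D$. In particular, the minimum of two supersolutions is a supersolution.

(ii) If uniformly Lipschitz supersolutions $v_k$ converge uniformly to $v>0$, then $v$ is a supersolution.
\end{lemma}
\begin{proof}
Let $0\le\varphi\in C_0^\infty(D)$.

(i) Put $\chi:=\min\{1,(w-v-\ve)_+/\ve\}$. Test the inequality for $v$ with $\chi\varphi$ and that for $w$ with $(1-\chi)\varphi$. Since $(A[w]-A[v])\cdot\nabla\chi\ge0$, we get
\[
\int\big(\chi A[v]+(1-\chi)A[w]\big)\cdot\nabla\varphi\ \ge\ \int\big(\chi f(v)+(1-\chi)f(w)\big)\varphi .
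\]
Let $\ve\to0$, and use that $\nabla v=\nabla w$ a.e.\ on $\{v=w\}$.

(ii) Test the inequality for $v_k$ with $\varphi\,(v-v_k+\|v-v_k\|_\infty)$. Together with the weak convergence of the gradients, this gives $\int\varphi\,(A[v_k]-A[v])\cdot\nabla(v_k-v)\to0$. Hence $\nabla v_k\to\nabla v$ locally in measure, and we may pass to the limit.
\end{proof}

For a unit vector $e$, define the {\bf stress field}
\[
T_e[w]:=\Big(\frac1p|\nabla w|^p-F(w)\Big)e-(\pd_ew)A[w].
\]

\begin{lemma}\label{lem:stress}
Let $w$ be a supersolution in $D$, and let $\mu:=-\pl(w)-f(w)$. For every Lipschitz function $\eta\ge0$ with compact support in $D$,
\begin{equation}\label{eq:stress}
\limsup_{h\downarrow0}\int\eta(x)\,\frac{w(x-he)-w(x)}{h}\,\mathrm{d}\mu(x)\ \le\ \int T_e[w]\cdot\nabla\eta\,\mathrm{d}x .
\end{equation}
If $w$ is a solution, then $\diver T_e[w]=0$.
\end{lemma}
\begin{proof}
Put $w^h:=w(\cdot-he)$. By convexity, $p\,A[w]\cdot\nabla(w^h-w)\le|\nabla w^h|^p-|\nabla w|^p$. Therefore
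\[
\int\eta\,(w^h-w)\,\mathrm{d}\mu\le\frac1p\int\big(\eta(\cdot+he)-\eta\big)|\nabla w|^p+\int(w^h-w)\big(A[w]\cdot\nabla\eta-\eta f(w)\big).
\]
Divide by $h$ and use dominated convergence. Since $\int\eta f(w)\pd_ew=-\int F(w)\pd_e\eta$, we obtain \eqref{eq:stress}. If $\mu=0$, apply \eqref{eq:stress} to both $e$ and $-e$.
\end{proof}

From now on in this section, $f$ and $u$ are as in Theorem~\ref{thm:sym}. Fix a unit vector $e$ and $\lambda>0$. We use coordinates $(y,z)$, where $y$ is the projection of $x$ on $e^\perp$ and $z=x\cdot e-\lambda$. The closure of the half-space $H:=\{z>0\}$ does not contain the origin. Define
\begin{equation}\label{eq:v}
u^*(y,z):=u(y,-z),\qquad v(y,z):=\min_{|s|\le|z|}u(y,s)=\min_{|\tau|\le1}u(y,\tau z).
\end{equation}
Then $0<v\le\min\{u,u^*\}<\infty$, and $v$ is nonincreasing in $z$ on $H$. On a bounded set, $v$ is unchanged if $u$ is replaced by the locally Lipschitz function $\min\{u,M\}$ with $M$ large. Hence $v$ is locally Lipschitz.

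\begin{lemma}\label{lem:super}
The function $v$ is a supersolution in $\R^d$.
\end{lemma}
\begin{proof}
A minimum of finitely many translates and reflections of $u$ is a supersolution wherever it is finite. Indeed, near a given point we may discard the functions that are infinite at that point, and use Lemma~\ref{lem:paste}(i). In particular, $w:=\min\{u,u^*\}$ is a supersolution in $\R^d$. By the same lemma, it suffices to consider $v$ near a point $(y_0,z_0)$ at which $v<w$.

At such a point the minimum over $s$ in \eqref{eq:v} is not attained at an endpoint. So there are $\ve>0$ and a bounded neighborhood of $(y_0,z_0)$ in which $|z-z_0|<\ve$ and all minimizers satisfy $|s|\le|z_0|-3\ve$. In this neighborhood,
\[
v(y,z)=\min_{|t|\le|z_0|-2\ve}u(y,z-z_0+t).
\]
Let $\{t_i\}$ be dense in this interval, and let $v_k$ be the minimum of $w$ and the translates corresponding to $t_1,\dots,t_k$. The $v_k$ are uniformly Lipschitz supersolutions that decrease to $v$. Lemma~\ref{lem:paste}(ii) completes the proof.
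\end{proof}

\begin{proposition}[Balancing]\label{prop:balance}
If $D\subset H$ is open and $\pd_zv\le-c<0$ a.e.\ in $D$, then $v$ is a solution in $D$.
\end{proposition}
\begin{proof}
We first estimate the stress at infinity. Let $M_R:=\sup_{|x|\ge R/2}u$, and let $w$ be $u$ or $v$. Let $\chi$ be a cutoff function supported in $B_{4R}\sm B_{R/2}$, equal to $1$ on $B_{2R}\sm B_R$, with $|\nabla\chi|\le C/R$. Testing the inequality for $w$ with $(2M_R-w)\chi^p$ and using Young's inequality, we get
\[
\int_{B_{2R}\sm B_R}\big(|\nabla w|^p+M_Rf(w)\big)\le CM_R^pR^{d-p}.
\]
Since $f$ is nondecreasing, $F(w)\le M_Rf(w)$ on this annulus. By \eqref{eq:decay},
\begin{equation}\label{eq:far}
\frac1R\int_{B_{2R}\sm B_R}\big(|T_e[u]|+|T_e[v]|\big)\to0\qquad\mbox{as } R\to\infty .
\end{equation}

Next we compare the normal stresses near the plane. Let $v$ be differentiable at $(y,z)$, where $0<z<\lambda$, and let $\tau$ be a minimizer in \eqref{eq:v}. The function $(y',z')\mapsto u(y',\tau z')$ touches $v$ from above at $(y,z)$. Hence
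\[
\nabla_yv(y,z)=\nabla_yu(y,\tau z),\qquad \pd_zv(y,z)=\tau\,(\pd_zu)(y,\tau z).
\]
Either $|\tau|=1$ or $(\pd_zu)(y,\tau z)=0$. Since $T_e[w]\cdot e$ depends only on $w$, $\nabla_yw$ and $|\pd_zw|$, in both cases
\begin{equation}\label{eq:near}
T_e[v](y,z)\cdot e=T_e[u](y,\tau z)\cdot e .
\end{equation}

Let $\chi_R\geq0$ equal $1$ on $B_R$ and vanish outside $B_{2R}$, with $|\nabla\chi_R|\le C/R$. Put $\eta:=\chi_R\min\{1,(z-\delta)_+/\delta\}$. Then
\[
\Big|\int(T_e[v]-T_e[u])\cdot\nabla\eta\Big|\le\frac CR\int_{B_{2R}\sm B_R}\big(|T_e[u]|+|T_e[v]|\big)+\frac1\delta\int_{\{\delta<z<2\delta\}}\chi_R\,\big|(T_e[v]-T_e[u])\cdot e\big| .
\]
The last term tends to zero with $\delta$, by \eqref{eq:near} and the continuity of $T_e[u]$ near the plane. By \eqref{eq:far},
\begin{equation}\label{eq:balance}
\lim_{R\to\infty}\ \limsup_{\delta\to0}\ \Big|\int(T_e[v]-T_e[u])\cdot\nabla\eta\Big|=0 .
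\end{equation}

Finally, let $\mu:=-\pl(v)-f(v)\ge0$, and let $K\subset D$ be compact. For $R$ large and $\delta$ small, $\eta=1$ on $K$. For small $h>0$, the quotient $(v(x-he)-v(x))/h$ is nonnegative on the support of $\eta$ and at least $c$ on $K$. Lemma~\ref{lem:stress}, applied to $v$ and to $u$, gives
\[
c\,\mu(K)\le\int T_e[v]\cdot\nabla\eta=\int(T_e[v]-T_e[u])\cdot\nabla\eta .
\]
By \eqref{eq:balance}, $\mu(K)=0$.
\end{proof}

\begin{definition}
Let $a\ne b$ and $e:=(b-a)/|b-a|$. The pair $(a,b)$ is a {\bf transversal chord} if $u(a)=u(b)<\infty$, $u>u(a)$ on the open segment between $a$ and $b$, and $\pd_eu(a)>0>\pd_eu(b)$.
\end{definition}

\begin{lemma}\label{lem:chord}
If $(a,b)$ is a transversal chord and $|a|\ne|b|$, then
\begin{equation}\label{eq:chord}
\nabla u(a)=\nabla u(b)-2\,\pd_eu(b)\,e .
\end{equation}
\end{lemma}
\begin{proof}
The statement is symmetric in $a$ and $b$, so let $|b|>|a|$. Then $\lambda:=e\cdot(a+b)/2>0$. Define $v$ with this $e$ and $\lambda$. On every parallel segment close to $[a,b]$, the function $u$ increases near the first endpoint, decreases near the second, and in between is larger than at both endpoints. So $v=\min\{u,u^*\}$ near $b$. Both $\pd_zu$ and $\pd_zu^*$ are negative at $b$. By Proposition~\ref{prop:balance} and (P1), $v$ is $C^1$ near $b$. It touches both $u$ and $u^*$ from below at $b$. Therefore $\nabla u(b)=\nabla u^*(b)$, which is \eqref{eq:chord}.
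\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
{\bf Step 1: a family of chords.} On a line that misses the origin, $u$ is a positive $C^1$ function that vanishes at infinity. By Sard's theorem in one variable, this restriction has a positive regular value below its maximum. A component of the corresponding superlevel set gives a transversal chord $(a_0,b_0)$.

Every nearby pair $(a,b)$ with $u(a)=u(b)$ is again a transversal chord. By the implicit function theorem, $a_0$ and $b_0$ thus have neighborhoods foliated by connected $C^2$ level surfaces $\Sigma_s$ and $\Sigma_s'$ of $u$, with the level $s$ in a common interval, such that every $(a,b)\in\Sigma_s\times\Sigma_s'$ is a transversal chord.

\medskip\noindent{\bf Step 2: local symmetry.} We claim that, possibly after passing to a subfamily of the same kind, there are a point $c$ and a function $\varrho$ such that
\begin{equation}\label{eq:spheres}
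|a-c|=|b-c|=\varrho(s)\qquad\mbox{for } a\in\Sigma_s,\ b\in\Sigma_s' .
\end{equation}
If $|a|=|b|$ for all chords of the family, this holds with $c=0$. Otherwise we pass to a subfamily in which always $|a|\ne|b|$, so that \eqref{eq:chord} holds. Then $|\nabla u(a)|=|\nabla u(b)|$, so this quantity is a function $k(s)$ of the level alone. With $\nu:=\nabla u/|\nabla u|$, \eqref{eq:chord} also gives
\[
a+\varrho\,\nu(a)=b+\varrho\,\nu(b)=:c,\qquad \varrho:=\frac{|a-b|^2}{2\,\nu(b)\cdot(a-b)}=\frac{|a-b|^2}{2\,\nu(a)\cdot(b-a)}>0 .
\]
Fix $b$, and differentiate $|a-b|^2=2\varrho\,\nu(b)\cdot(a-b)$ with respect to $a$ in a direction $\xi$ tangent to $\Sigma_s$. We get
\[
(\pd_\xi\varrho)\,\nu(b)\cdot(a-b)=\big(a-b-\varrho\,\nu(b)\big)\cdot\xi=-\varrho\,\nu(a)\cdot\xi=0 .
\]
So $\varrho$ does not depend on $a\in\Sigma_s$, and likewise it does not depend on $b\in\Sigma_s'$. Hence $\varrho$ and $c$ are $C^1$ functions of $s$ alone.

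Differentiating $|x-c(u(x))|=\varrho(u(x))$ in the direction $\nu(x)$ gives $c'(s)\cdot\nu(x)=\varrho'(s)+1/k(s)$. As $x$ runs over $\Sigma_s'$, the vector $\nu(x)=(c-x)/\varrho$ runs over an open subset of the unit sphere. Therefore $c'=0$, and \eqref{eq:spheres} follows.

By \eqref{eq:spheres}, $u(x)=\phi(|x-c|)$ near an endpoint $b$. Moreover $\phi'<0$ there, since $\pd_eu(b)<0$ and $e\cdot(b-c)=|b-a|/2>0$.

\medskip\noindent{\bf Step 3: continuation.} Extend $\phi$ to the maximal interval $(r_0,r_1)\subset(0,\infty)$ on which
\begin{equation}\label{eq:radial}
\big(r^{d-1}|\phi'|^{p-1}\big)'=r^{d-1}f(\phi),\qquad\phi>0,\quad\phi'<0 .
\end{equation}
Put $\Phi(x):=\phi(|x-c|)$ on the connected set $\Omega:=\{r_0<|x-c|<r_1\}\sm\{0\}$. Consider the nonempty open set of points near which $u=\Phi$. At a limit point of this set in $\Omega$ we have $\nabla u=\nabla\Phi\ne0$. Near such a point both functions are $C^2$, and $u-\Phi$ solves a linear elliptic equation with Lipschitz principal coefficients and bounded lower order coefficients. By unique continuation for such equations \cite{AKS}, $u-\Phi$ vanishes near that point. Thus $u=\Phi$ in $\Omega$.

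If an endpoint $r_i$ is positive and finite, then $S_{r_i}(c)$ contains points at which $u$ is $C^1$. So $\phi$ has a positive finite limit and $\phi'$ has a finite limit at $r_i$, and maximality forces $\phi'(r_i)=0$. This is impossible at $r_1$, since $r^{d-1}|\phi'|^{p-1}$ increases. Hence $r_1=\infty$.

Suppose that $r_0>0$, and fix $M>\phi(r_0)$. By Lemma~\ref{lem:paste}(i), $-\pl(\min\{u,M\})$ is a nonnegative measure on $\R^d$. For $r>r_0$, its mass in $B_r(c)$ satisfies
\[
|S_r|\,|\phi'(r)|^{p-1}\ \ge\ \int_{B_{r_0}(c)\cap\{u<M\}}f(u)\,\mathrm{d}x>0 .
\]
This contradicts $\phi'(r_0)=0$. So $r_0=0$, and by continuity $u=\Phi$ in $\R^d\sm\{c\}$. In particular, $u$ can be infinite only at $c$.
\end{proof}

\section{Limiting dilated solutions and trivial singularities}\label{sec:limit}

Let $\phi(r)$ be the profile of a radial solution of \eqref{eq:1} with $\phi'<0$. In the variables
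\[
t=\log r,\qquad\omega=r^\theta\phi,\qquad\psi=r^{(\theta+1)(p-1)}|\phi'|^{p-1},
\]
the radial equation becomes the autonomous system
\begin{equation}\label{eq:sys}
\dot\omega=\theta\omega-\psi^{1/(p-1)},\qquad\dot\psi=\omega^q-\kappa\psi .
\end{equation}
Its equilibria in the closed quadrant are $O=(0,0)$ and $Z=(L,(\theta L)^{p-1})$. We use the energy (cf.\ \cite{BV,GV})
\[
E(\omega,\psi):=\Big[\frac{\psi^{p'}}{p'}-\theta\omega\psi+\frac{(\theta\omega)^p}{p}\Big]+\Psi(\omega),\qquad\Psi(\omega):=\frac{\omega^{q+1}}{q+1}-\frac{\kappa\theta^{p-1}}{p}\,\omega^p .
\]
The bracket is nonnegative and vanishes exactly when $\dot\omega=0$. The function $\Psi$ decreases on $(0,L)$ and increases on $(L,\infty)$. So $Z$ is the unique minimum point of $E$, this minimum is nondegenerate, and $E(Z)<0=E(O)$. A direct computation gives
\begin{equation}\label{eq:Edot}
\dot E=(\theta-\kappa)\big(\theta\omega-\psi^{1/(p-1)}\big)\big((\theta\omega)^{p-1}-\psi\big).
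\end{equation}
Here $\theta-\kappa$ has the sign of $q_2-q$, and the product of the other two factors is positive unless $\dot\omega=0$.

\begin{proposition}\label{prop:limit}
Let $q_1<q<q_3$, and let $w\le C|x|^{-\theta}$ be a positive solution of \eqref{eq:1} in $\R^d\sm\{0\}$. Then $w$ is radial about some point, which is the origin if the singularity there is not removable. Moreover:
\begin{enumerate}
\item[(i)] If $q<q_2$, then either $w=L|x|^{-\theta}$, or $|x|^\theta w$ tends to $L$ at the origin and to $0$ at infinity.
\item[(ii)] If $q>q_2$, then either $w=L|x|^{-\theta}$, or $|x|^\theta w$ tends to $0$ at the origin and to $L$ at infinity.
\item[(iii)] If $q=q_2$ and $\liminf_{x\to0}|x|^\theta w>0$, then $w$ is a Fowler solution. Its orbit has $E<0$, and $|\nabla w|\asymp|x|^{-\theta-1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
The inequality $q<q_3$ means that $\theta>\gamma$. By Lemma~\ref{lem:rem}, Theorem~\ref{thm:sym} applies, so $w=\phi(|x-c|)$ with $\phi'<0$. By \eqref{eq:harnack}, the corresponding orbit of \eqref{eq:sys} is bounded.

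Let $q\ne q_2$. Then $E$ is monotone along the orbit. Every limit of time translates of the orbit as $t\to\pm\infty$ is a solution with constant energy, and so is an equilibrium by \eqref{eq:Edot}. Hence the orbit converges at both ends. If it is not constant, the two limits have different energies, and the sign in \eqref{eq:Edot} gives (i) and (ii). In case (i) the profile $\phi$ is unbounded, so $c=0$.

In case (iii), $c=0$ and $E$ is constant. Let $\ell:=\liminf_{t\to-\infty}\omega>0$. A limit of time translates is an orbit with the same energy on which $\omega$ attains its minimum $\ell$. At that time $\psi=(\theta\ell)^{p-1}$ and $\ddot\omega\ge0$, so $\dot\psi\le0$, that is, $\ell\le L$. Thus $E=\Psi(\ell)<0$.

Now $E$ is strictly convex in $\psi$, and $E\ge0$ on the boundary of the quadrant, since $\kappa=\theta$. By the shape of $\Psi$, each level set $\{E=E_0\}$ with $E(Z)<E_0<0$ is therefore a closed curve in the open quadrant that contains no equilibrium. So the orbit is such a curve or the point $Z$.
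\end{proof}

\begin{lemma}\label{lem:small}
Let $u$ be a positive solution of \eqref{eq:1} near $\zeta$. If $|x|^\theta u(x)\to0$ as $x\to\zeta$, then the singularity is trivial.
\end{lemma}
\begin{proof}
By \eqref{eq:harnack}, (P1) and Lemma~\ref{lem:harm}, every sequence $R_j\to\zeta$ has a subsequence along which
\begin{equation}\label{eq:ab}
\frac{u(R_j\,\cdot)}{\min_{S_{R_j}}u}\to a+b\Gamma\quad\mbox{in } C^1_{\rm loc}(\R^d\sm\{0\}),\qquad\frac{m(R_jr)}{m(R_j)}\to ar^\theta+br^{\theta-\alpha},
\end{equation}
where $a,b\ge0$ and $a+b=1$. Fix $\Lambda$ with $\Lambda^\theta>4$ and $\Lambda^{\alpha-\theta}>4$. By \eqref{eq:ab},
\[
\max\{m(\Lambda r),m(r/\Lambda)\}\ge2m(r)\qquad\mbox{for } r \mbox{ near }\zeta .
\]
Put $\Lambda_\zeta:=\Lambda$ if $\zeta=\infty$, and $\Lambda_\zeta:=1/\Lambda$ if $\zeta=0$. If $m(\Lambda_\zeta r)\ge2m(r)$ for one such $r$, then the same holds at $\Lambda_\zeta r$, and by induction $m$ is unbounded. Hence $m(r)\le\frac12m(r/\Lambda_\zeta)$ near $\zeta$. So $m$ decays like a power. Moreover, in \eqref{eq:ab} we always have $b=0$ if $\zeta=0$, and $a=0$ if $\zeta=\infty$.

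If $\zeta=0$, it follows that $u=O(|x|^{-\ve})$ for every $\ve>0$, and Lemma~\ref{lem:rem} applies. If $\zeta=\infty$, the flux $I(r)$ of $u$ through $S_r$ satisfies, uniformly for $x\in S_r$,
\[
I(r)=(1+o(1))\,|S_1|\,\big(\alpha r^\alpha u(x)\big)^{p-1},\qquad0\le I'(r)=\int_{S_r}u^q\le\frac Cr\,m(r)^{q+1-p}I(r).
\]
Thus $I'/I$ is integrable at infinity. So $I$, and with it $u/\Gamma$, has a positive finite limit.
\end{proof}

\section{The critical case}\label{sec:crit}

In this section $q=q_2$, so $\theta=(d-p)/p=\alpha/p'$. We fix a positive solution $u$ in a punctured neighborhood $X$ of $\zeta$, and assume no bound on it.

We use blow-up analysis with the Pohozaev identity, a method due to Schoen for $p=2$ (cf.\ \cite{KMPS}). For solutions without singularities, Qin and Zhang \cite{QZ} and Zhang \cite{Zhang} recently developed it for the $p$-Laplacian and obtained a Schoen-type Harnack inequality. Lemmas \ref{lem:entire}--\ref{lem:range} overlap with their work. We give full proofs, since we need to follow the blow-up past the singular point. The first lemma is proved in Appendix~\ref{sec:app}.

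\begin{lemma}\label{lem:entire}
If $w$ is a positive solution of \eqref{eq:1} in $\R^d$ and $w\le w(0)=1$, then $w$ is the function $U$ in \eqref{eq:bubble}.
\end{lemma}

Define the {\bf Pohozaev integrals}
\[
\HH_0(w,r):=\int_{S_r}\Big(|\nabla w|^{p-2}\pd_rw\,(\theta w+r\pd_rw)-\frac rp|\nabla w|^p\Big),\qquad\HH(w,r):=\HH_0(w,r)+\int_{S_r}\frac{r\,w^{q+1}}{q+1}.
\]
By Lemma~\ref{lem:stress}, the continuous field $\theta uA[u]-\sum_ix_iT_{e_i}[u]$ is divergence free. So $\HH(u,r)$ does not depend on $r$. For the same reason, $\HH(u(x_0+\cdot),r)=0$ whenever $\overline{B_r(x_0)}\subset X$.

If $G(x)=u(x_0+Rx)/k$ and $\ve=R^\theta k$, then
\begin{equation}\label{eq:scale}
-\pl(G)=\ve^{q+1-p}G^q,\qquad\frac{\HH(u(x_0+\cdot),Rr)}{\ve^p}=\HH_0(G,r)+\ve^{q+1-p}\int_{S_r}\frac{r\,G^{q+1}}{q+1}.
\end{equation}
We also note that
\begin{equation}\label{eq:mass}
\HH_0(a+b\Gamma,r)=-\theta\,|S_1|\,a\,(\alpha b)^{p-1}\qquad\mbox{for } a,b\ge0 .
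\end{equation}

\begin{lemma}\label{lem:rigid}
Let $G\ge0$ be $p$-superharmonic in $\R^d\sm\{0\}$ and $p$-harmonic in a punctured ball about the origin. Assume that $G/\Gamma\to1$ at the origin, and that $\HH_0(G,r)=0$ for small $r$. Then $G=\Gamma$.
\end{lemma}
\begin{proof}
Comparison with $(1-\ve)(\Gamma-R^{-\alpha})$ in $B_R\sm\{0\}$ gives $G\ge\Gamma$. The set $\{G=\Gamma\}$ is closed in $\R^d\sm\{0\}$ by lower semicontinuity. It is also open. Indeed, let $x_0$ belong to it, and let $B$ be a small ball about $x_0$. If $G\not\equiv\Gamma$ on $\pd B$, choose a continuous function $\varphi\not\equiv\Gamma$ on $\pd B$ with $\Gamma\le\varphi\le G$. Its $p$-harmonic extension lies between $\Gamma$ and $G$, so it touches $\Gamma$ at $x_0$. Since $\Gamma$ has no critical points, (P3) shows that it equals $\Gamma$ in $B$, which is a contradiction.

It remains to exclude the case $G>\Gamma$. Comparison with $(1\pm\ve)\Gamma+{\rm const}$ in a small punctured ball then gives $0<c\le G-\Gamma\le C$ near the origin. Write
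\[
G_r(x):=r^\alpha G(rx)=\Gamma(x)+r^\alpha h_r(x),\qquad c\le h_r\le C\quad\mbox{near } S_1 .
\]
By (P1), $G_r\to\Gamma$ in $C^{1,\beta}$ near $S_1$ as $r\to0$, for some $\beta>0$. So $h_r$ solves there a linear uniformly elliptic equation in divergence form with uniformly H\"older coefficients, and $|\nabla h_r|\le C$ on $S_1$.

The flux of $G_r$ through $S_1$ does not depend on $r$, so it equals that of $\Gamma$. Taylor expansion of the flux gives $\int_{S_1}x\cdot\nabla h_r=O(r^\alpha)$. Expanding $\HH_0$ in the same way, we find, with a constant $c'=c'(d,p)$,
\[
0=\HH_0(G_r,1)-\HH_0(\Gamma,1)=r^\alpha\int_{S_1}\big(c'\,x\cdot\nabla h_r-\theta\alpha^{p-1}h_r\big)+O(r^{2\alpha}).
\]
Hence $\int_{S_1}h_r=O(r^\alpha)$, which contradicts $h_r\ge c$.
\end{proof}

\begin{definition}
Let $x_j\to\zeta$ and $\lambda_j:=u(x_j)^{-1/\theta}$. We call $\{x_j\}$ a {\bf bubbling sequence} if $\lambda_j/|x_j|\to0$ and $\lambda_j^\theta u(x_j+\lambda_j\,\cdot)\to U$ in $C^1_{\rm loc}(\R^d)$. We then write $U_j(R)$ for the value of $\lambda_j^{-\theta}U(\cdot/\lambda_j)$ on $S_R$.
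\end{definition}

By \eqref{eq:bubble}, for $R\ge\lambda_j$ we have
\begin{equation}\label{eq:tail}
U_j(R)^{p-1}\asymp\frac1{u(x_j)R^{d-p}},\qquad R^\theta U_j(R)\asymp\Big(\frac{\lambda_j}R\Big)^{\alpha-\theta}.
\end{equation}
In the proofs below we pass to subsequences without changing notation.

\begin{lemma}\label{lem:select}
Let $z_j\to\zeta$, $r_j\le|z_j|/2$ and $r_j^\theta u(z_j)\to\infty$. Then there are a bubbling sequence $\{x_j\}$ and balls $B_{\delta_j}(x_j)\subset B_{r_j}(z_j)$ such that
\[
\delta_j/\lambda_j\to\infty,\qquad\delta_j^{d-p}u(x_j)\ge r_j^{d-p}u(z_j),\qquad u\le2^{d-p}u(x_j)\ \mbox{ in } B_{\delta_j/2}(x_j).
\]
\end{lemma}
\begin{proof}
Let $x_j$ maximize $(r_j-|x-z_j|)^{d-p}u(x)$ in $B_{r_j}(z_j)$, and put $\delta_j:=r_j-|x_j-z_j|\le|x_j|$. Maximality gives the second assertion, and also
\[
u(x)\le\big(1-|x-x_j|/\delta_j\big)^{p-d}u(x_j)\qquad\mbox{in } B_{\delta_j}(x_j),
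\]
which implies the third. Since $d-p>\theta$ and $\delta_j\le r_j$, we have $\delta_j^\theta u(x_j)\ge r_j^\theta u(z_j)\to\infty$, which is the first. By (P1), (P2) and Lemma~\ref{lem:entire}, $\{x_j\}$ is a bubbling sequence.
\end{proof}

\begin{lemma}\label{lem:range}
Let $\{x_j\}$ be a bubbling sequence. Assume that $\sigma_j\le|x_j|/4$ and $u\le Cu(x_j)$ in $B_{2\sigma_j}(x_j)$. Then $u(x)/U_j(|x-x_j|)\to1$ uniformly for $|x-x_j|\le\sigma_j$.
\end{lemma}
\begin{proof}
Suppose not. Then for some $\ve\in(0,1/2)$ there is a smallest radius $R_j\le\sigma_j$ such that $|u/U_j(R_j)-1|=\ve$ at some point of $S_{R_j}(x_j)$. Necessarily $R_j/\lambda_j\to\infty$. Put
\[
G_j(x):=u(x_j+R_jx)/U_j(R_j).
\]
The domains of these functions exhaust $\R^d$ minus at most one point. By (P5), $G_j\to G$ a.e., where $G\geq 0$ is $p$-superharmonic in $\R^d$. By the choice of $R_j$, \eqref{eq:scale} and \eqref{eq:tail}, the convergence holds in $C^1_{\rm loc}(B_1\sm\{0\})$. On this set $G$ is $p$-harmonic and $G\asymp\Gamma$. Also $\HH_0(G,r)=0$ for $r<1$.

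Since $U^q$ is integrable, dominated convergence shows that the integrals of $u^q$ and of $U_j(|\cdot-x_j|)^q$ over $B_{R_j/2}(x_j)$ have ratio tending to $1$. So $G$ and $\Gamma$ have the same flux through $S_{1/2}$. By (P4) and (P1), $G/\Gamma\to1$ at the origin. Lemma~\ref{lem:rigid} gives $G=\Gamma$ in $\R^d\sm\{0\}$.

Let $K:=\{1/2\le|x|\le3/2\}$. By (P5), the mass of $-\pl(G_j)$ on $K$ tends to zero. Together with \eqref{eq:tail}, this gives
\[
\int_{x_j+R_jK}u^{q+1}\le Cu(x_j)\int_{x_j+R_jK}u^q=Cu(x_j)\,U_j(R_j)^{p-1}R_j^{d-p}\cdot o(1)\to0 .
\]
It follows that $R_j^\theta u$ is bounded on $\{3R_j/4\le|x-x_j|\le5R_j/4\}$. Otherwise Lemma~\ref{lem:select}, with $r_j=R_j/4$, would give balls in $x_j+R_jK$ on which the integral of $u^{q+1}$ tends to $\int_{B_1}U^{q+1}>0$.

Thus $G_j$ solves an equation with a uniformly bounded potential in $\{3/4<|x|<5/4\}$. By (P2) and (P1), $G_j\to\Gamma=1$ uniformly on $S_1$. This contradicts the choice of $R_j$.
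\end{proof}

\begin{lemma}\label{lem:profile}
Let $\rho_j\to\zeta$, and assume that $\{u_{\rho_j}\}$ is not locally bounded in $\R^d\sm\{0\}$. Then, along a subsequence, there are $\ve_j\to0$ and $\xi\in\R^d\sm\{0\}$ such that
\begin{equation}\label{eq:profile}
m(\rho_jr)/\ve_j\to r^\theta(r+|\xi|)^{-\alpha}\qquad\mbox{locally uniformly in } r\in(0,\infty).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:select} there is a bubbling sequence with $x_j/\rho_j\to\xi\in\R^d\sm\{0\}$. Let $\{x_j\}$ be any such sequence. We claim that
\begin{equation}\label{eq:claim}
u\le Cu(x_j)\qquad\mbox{in } B_{|x_j|/4}(x_j).
\end{equation}
Comparison with a radial $p$-harmonic function in $\{\lambda_j<|x-x_j|<3|x_j|/4\}$ gives
\begin{equation}\label{eq:lower}
u^{p-1}\ge\frac c{u(x_j)|x_j|^{d-p}}\qquad\mbox{in } B_{|x_j|/2}(x_j).
\end{equation}
Suppose that $u(z_j)/u(x_j)\to\infty$ for some $z_j\in B_{|x_j|/4}(x_j)$. Lemma~\ref{lem:select}, with $r_j=|x_j|/4$, gives a second bubbling sequence $\{x_j'\}$ and radii $\delta_j$. Apply Lemma~\ref{lem:range} to it with $\sigma_j=\delta_j/4$. By \eqref{eq:tail}, on $S_{\delta_j/4}(x_j')$ we obtain
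\[
u^{p-1}\le\frac C{u(x_j')\delta_j^{d-p}}\le\frac C{u(z_j)|x_j|^{d-p}} .
\]
This contradicts \eqref{eq:lower} and proves \eqref{eq:claim}.

Put $G_j:=u(\rho_j\,\cdot)/U_j(\rho_j)$. By \eqref{eq:claim} and Lemma~\ref{lem:range}, $G_j\to\Gamma(\cdot-\xi)$ in a punctured ball about $\xi$. By (P5) and Lemma~\ref{lem:rigid}, this convergence holds a.e.\ in $\R^d$.

If $\{u_{\rho_j}\}$ were not locally bounded in $\R^d\sm\{0,\xi\}$, then Lemma~\ref{lem:select}, with $r_j$ a small multiple of $\rho_j$, would give a bubbling sequence with a limit $\xi'\notin\{0,\xi\}$. By the above, constant multiples of $G_j$ would then converge a.e.\ to $\Gamma(\cdot-\xi')$, which is impossible. Hence, by (P2) and (P1), $G_j\to\Gamma(\cdot-\xi)$ locally uniformly in $\R^d\sm\{0,\xi\}$. In a small ball about $\xi$ the functions $G_j$ are large, by the minimum principle. So \eqref{eq:profile} holds with $\ve_j:=\rho_j^\theta U_j(\rho_j)$, and $\ve_j\to0$ by \eqref{eq:tail}.
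\end{proof}

We call $s_j\to\zeta$ a {\bf neck sequence} if $m(s_j)\to0$, and $s_j$ minimizes $m$ on an interval $[a_j,b_j]$ with $s_j/a_j\to\infty$ and $b_j/s_j\to\infty$.

\begin{lemma}\label{lem:neck}
There is no neck sequence.
\end{lemma}
\begin{proof}
Suppose that $\{s_j\}$ is one. Then $\liminf_jm(s_jr)/m(s_j)\ge1$ for every $r>0$. The limit in \eqref{eq:profile} tends to zero as $r\to0$, so by Lemma~\ref{lem:profile} the sequence $\{u_{s_j}\}$ is locally bounded. By (P1), (P2) and Lemma~\ref{lem:harm},
\[
u_{s_j}/m(s_j)\to a+b\Gamma\qquad\mbox{in } C^1_{\rm loc}(\R^d\sm\{0\}).
\]
Since $ar^\theta+br^{\theta-\alpha}\ge1$ for all $r>0$, both $a$ and $b$ are positive. By \eqref{eq:scale} and \eqref{eq:mass},
\[
\HH(u,s_j)=-m(s_j)^p\big(\theta|S_1|\,a(\alpha b)^{p-1}+o(1)\big).
\]
The right-hand side is nonzero for large $j$ and tends to zero. The left-hand side does not depend on $j$. This is a contradiction.
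\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fuchs}]
If the singularity is not Fuchsian, then \eqref{eq:profile} holds along some sequence $\rho_j\to\zeta$. We may assume that $|\log(\rho_{j+1}/\rho_j)|\to\infty$. Let $s_j$ minimize $m$ between $\rho_j$ and $\rho_{j+1}$. The limit in \eqref{eq:profile} tends to zero both at $0$ and at $\infty$. Hence $m(s_j)/\ve_j\to0$ and $m(s_j)/\ve_{j+1}\to0$. Since that limit is positive and the convergence is locally uniform, $|\log(s_j/\rho_j)|$ and $|\log(s_j/\rho_{j+1})|$ tend to infinity. So $\{s_j\}$ is a neck sequence, contrary to Lemma~\ref{lem:neck}.
\end{proof}

\section{Proofs of theorems~\ref{thm:local} and \ref{thm:global}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The singularity is Fuchsian, by (P6), by Theorem~\ref{thm:fuchs}, or by assumption. Since it is not trivial, Lemma~\ref{lem:small} and \eqref{eq:harnack} give $\limsup_{r\to\zeta}m(r)>0$.

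\medskip\noindent{\bf Step 1: the lower bound.} Suppose that $\liminf_{r\to\zeta}m(r)=0$. Fix $\ve>0$ smaller than both $L$ and $\limsup_{r\to\zeta}m(r)$. There are intervals $[a_j,b_j]$ tending to $\zeta$ such that $m=\ve$ at their endpoints, $m<\ve$ inside, and the minimum values $m(s_j)$ tend to zero. By \eqref{eq:harnack}, $s_j/a_j\to\infty$ and $b_j/s_j\to\infty$.

For $q=q_2$ this contradicts Lemma~\ref{lem:neck}. For $q<q_2$, a limiting dilated solution $w$ along $\{b_j\}$ is positive and satisfies $r^\theta\min_{S_r}w\le\ve<L$ for all $r\le1$. This contradicts Proposition~\ref{prop:limit}(i). For $q>q_2$ we use $\{a_j\}$ and Proposition~\ref{prop:limit}(ii) in the same way.

Thus $u\asymp|x|^{-\theta}$ near $\zeta$. If $q\ne q_2$, then by Proposition~\ref{prop:limit} the only limiting dilated solution is $L|x|^{-\theta}$, and (i) follows.

From now on $q=q_2$. Every limiting dilated solution is then a Fowler solution. In particular, $|\nabla u|\asymp|x|^{-\theta-1}$ near $\zeta$, so the dilatations converge with all their derivatives. As in the case $p=2$ \cite{KMPS}, we use the linearized equation to select a single limit.

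\medskip\noindent{\bf Step 2: the rate of symmetrization.} The angular derivatives $\varphi_{ik}:=x_i\pd_ku-x_k\pd_iu$ have zero mean on spheres and solve the linearization of \eqref{eq:1} at $u$. The function
\[
N(r):=r^\theta\max_{i,k}\max_{S_r}|\varphi_{ik}|
\]
is bounded near $\zeta$. We claim that for some $\Lambda>1$,
\begin{equation}\label{eq:N}
N(r)\le\frac12\sup_{r/\Lambda\le s\le\Lambda r}N(s)\qquad\mbox{for all } r\mbox{ near }\zeta .
\end{equation}
Otherwise the inequality fails with $\Lambda=j$ at some $r_j$, where $[r_j/j,jr_j]$ tends to $\zeta$. For suitable $i,k$, a subsequence of $r_j^\theta\varphi_{ik}(r_j\,\cdot)/N(r_j)$ then converges to a nonzero solution $\varphi$ of the linearized equation at a Fowler solution $\phi(|x|)$. It has zero spherical means, and $|\varphi|\le2|x|^{-\theta}$ in $\R^d\sm\{0\}$.

The coefficient $y(r)$ of $\varphi$ with respect to a spherical harmonic of degree $\ell\ge1$ satisfies
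\[
-(p-1)\big(r^{d-1}|\phi'|^{p-2}y'\big)'+\mu_\ell\,r^{d-3}|\phi'|^{p-2}y=q\,r^{d-1}\phi^{q-1}y,\qquad\mu_\ell:=\ell(\ell+d-2).
\]
By translation invariance, $\phi'$ solves this equation for $\ell=1$. So $g:=y/\phi'$ satisfies
\[
(p-1)(kg')'=(\mu_\ell-\mu_1)\,\frac{kg}{r^2},\qquad k:=r^{d-1}|\phi'|^p\asymp\frac1r,\qquad|g|\le Cr .
\]
Suppose that $g\not\equiv0$. Since $g(0+)=0$, after a change of sign there is a point at which $g>0$ and $g'>0$. Beyond that point $kg'$ is nondecreasing, so $g\ge cr^2$ for large $r$. This is impossible. Hence $\varphi=0$, and this contradiction proves \eqref{eq:N}.

Iterating \eqref{eq:N} gives $N(r)=O(e^{-\delta|t|})$ for some $\delta>0$, where $t=\log r$. By Schauder estimates the same bound holds for $r^{\theta+1}|\nabla\varphi_{ik}|$ on $S_r$. Consequently, the oscillations of $r^\theta u$ and $r^{\theta+1}\pd_ru$ on $S_r$, and the tangential part of $r^{\theta+1}\nabla u$, are all $O(e^{-\delta|t|})$.

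\medskip\noindent{\bf Step 3: the limit.} Let $\omega(t)$ and $\psi(t)$ be the means over $S_r$ of $r^\theta u$ and of $-r^{(\theta+1)(p-1)}|\nabla u|^{p-2}\pd_ru$. As $r\to\zeta$, all limit points of $(\omega,\psi)$ lie on orbits of Fowler solutions. So $(\omega,\psi)$ eventually stays in a compact subset of the open quadrant. By the divergence theorem and Step 2, it solves \eqref{eq:sys} up to an error $O(e^{-\delta|t|})$. By \eqref{eq:Edot},
\[
E(\omega,\psi)=E_0+O(e^{-\delta|t|})\qquad\mbox{for some } E_0\in[E(Z),0).
\]
If $E_0=E(Z)$, then $|(\omega,\psi)-Z|=O(e^{-\delta|t|/2})$, because the minimum is nondegenerate.

Otherwise $\{E=E_0\}$ is a periodic orbit. Near it there are smooth coordinates $(E,\vartheta)$, with $\vartheta\in\R/\mathbb{Z}$, in which \eqref{eq:sys} reads $\dot E=0$, $\dot\vartheta=1/\tau(E)$, where $\tau(E)$ is the period. Along our curve $\dot\vartheta=1/\tau(E_0)+O(e^{-\delta|t|})$, so $\vartheta=\vartheta_0+t/\tau(E_0)+O(e^{-\delta|t|})$. In both cases $\omega$ is exponentially close to the profile of a single Fowler solution. Together with Step 2, this proves (ii).
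\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By (P6) or Theorem~\ref{thm:fuchs}, the singularities at $0$ and $\infty$ are Fuchsian, so $u\le C|x|^{-\theta}$ in $\R^d\sm\{0\}$. By Theorem~\ref{thm:local}, $\liminf_{x\to0}|x|^\theta u>0$. The assertions now follow from Proposition~\ref{prop:limit} and Lemma~\ref{lem:small}.
\end{proof}

\section{Further examples and remarks}\label{sec:ex}

We first show that symmetry breaks at the exponent $q_3$.

\begin{example}\label{ex:sharp}
Let $p<d-1$. A positive function $u=|x|^{-\theta}\omega(x/|x|)$ solves \eqref{eq:1} if and only if
\[
-\diver_{S_1}\big(b^{p-2}\nabla\omega\big)+\theta\kappa\,b^{p-2}\omega-\omega^q=0\quad\mbox{on } S_1,\qquad b:=\big(\theta^2\omega^2+|\nabla\omega|^2\big)^{1/2}.
\]
Near the branch of constant solutions $\omega=L(q)$, the left-hand side is a smooth map of $(\omega,q)\in C^{2,\beta}(S_1)\times\R$ into $C^\beta(S_1)$. Its linearization at $\omega=L$ is
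\[
(\theta L)^{p-2}\big(-\Delta_{S_1}-p\kappa\big).
\]
We have $\mathrm{d}\kappa/\mathrm{d}q>0$, and $p\kappa=d-1$ exactly when $q=q_3$. Among functions of $x_1$ alone, $d-1$ is a simple eigenvalue of $-\Delta_{S_1}$. By the Crandall--Rabinowitz theorem \cite{CR}, a curve of nonconstant positive solutions bifurcates from $(L(q_3),q_3)$.

So there are exponents $q$ arbitrarily close to $q_3$ for which \eqref{eq:1} has a solution $u\asymp|x|^{-\theta}$ that is not asymptotically radial. Since $\theta=\gamma$ at $q=q_3$, this proves Remarks~\ref{rem:1}(1).
\end{example}

Theorem~\ref{thm:local} does not address non-Fuchsian singularities for $q>q_2$. We end by showing that the balancing argument also applies in the presence of a Hardy potential, the model Fuchsian potential of \cite{FP}.

\begin{theorem}\label{thm:hardy}
Let $f$ be as in Theorem~\ref{thm:sym}, and let $c_0>0$. Let $u$ be a positive solution of
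\[
-\pl(u)-c_0\frac{u^{p-1}}{|x|^p}=f(u)\qquad\mbox{in }\R^d\sm\{0\}
\]
that tends to infinity at the origin and satisfies \eqref{eq:decay}. Then $u$ is radial.
\end{theorem}
\begin{proof}
We follow Section~\ref{sec:sym} with $\tilde f(x,s):=f(s)+c_0|x|^{-p}s^{p-1}$ and its primitive $\tilde F(x,s)$ in place of $f$ and $F$. Lemma~\ref{lem:paste} is unchanged. For $(y,z)\in H$ and $|s|\le z$, the point $(y,s)$ is no farther from the origin than $(y,z)$. Hence the translates and reflections in the proof of Lemma~\ref{lem:super} are supersolutions in the parts of $H$ where they are used. That proof now gives $-\pl(v)\ge\tilde f(x,v)$ in $H$ and $-\pl(v)\ge0$ in $\R^d$.

This suffices for \eqref{eq:far} with the integral restricted to $H$. Identity \eqref{eq:near} holds up to an error $O(z)$, locally uniformly in $y$. So \eqref{eq:balance} remains true. The right-hand side of \eqref{eq:stress} acquires the term $-\int\eta\,(\pd_e\tilde F)(x,w)$, where $\pd_e$ acts on the variable $x$ only. For $v$ this right-hand side is nonnegative, and for $u$ it is zero. Subtracting, we get
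\[
c_0\int\eta\,\frac{x\cdot e}{|x|^{p+2}}\,(u^p-v^p)\ \le\ \int(T_e[v]-T_e[u])\cdot\nabla\eta .
\]
By \eqref{eq:balance}, $u=v\le u^*$ in $H$. Letting $\lambda\to0$, for both $e$ and $-e$, shows that $u$ is even about every hyperplane through the origin.
\end{proof}

\appendix
\section{Entire solutions that attain their maximum}\label{sec:app}

Here we prove Lemma~\ref{lem:entire}. Identity \eqref{eq:bochner} below is the Obata-type identity of \cite{SZ,Ou}, and the translation argument follows Modica \cite{Mod}.

Let $w$ be a positive entire solution with $q=q_2$. Put $g:=w^{-1/\theta}$, $Y:=A[g]$ and $b:=d/p'$. The equation becomes
\[
\diver Y=P,\qquad P:=\frac{b|\nabla g|^p+\theta^{1-p}}g .
\]
On $\{\nabla g\ne0\}$ define
\[
a:=I+(p-2)\frac{\nabla g\otimes\nabla g}{|\nabla g|^2},\qquad\mathbf A:=|\nabla g|^{p-2}a,\qquad M:=DY-\frac PdI,
\]
and let $\mathcal Lh:=g^{d-2}\diver(g^{2-d}\mathbf A\nabla h)$. Since $DY=\mathbf AD^2g$, the matrix $M$ is similar to a symmetric one. So $\tr M^2\ge0$, with equality only if $M=0$. Differentiation gives
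\[
\mathbf A\nabla g=(p-1)Y,\qquad g\mathbf A\nabla P=d(p-1)MY,\qquad\diver(MY)=\tr M^2+\frac{d-1}d\,Y\cdot\nabla P .
\]
Consequently,
\begin{equation}\label{eq:bochner}
\mathcal LP=\frac{d(p-1)}g\tr M^2\ge0,\qquad\mathcal L\log g=\frac{p-1}{g^2}\big(\theta^{1-p}-\theta|\nabla g|^p\big).
\end{equation}
For $k>0$ put $g_k(x):=k^{-1}\big(\theta^{1-p}+b(k|x|/d)^{p'}\big)$. The function $g_k^{-\theta}$ is a dilatation of $U$, for which $P\equiv k$. It equals $U$ when $k=\theta^{1-p}$.

\begin{lemma}\label{lem:max}
If $P$ attains its supremum $k$ over $\R^d$, then $g$ is a translate of $g_k$.
\end{lemma}
\begin{proof}
Suppose first that the supremum is attained in a component $\Omega$ of $\{\nabla g\ne0\}$. By \eqref{eq:bochner} and the strong maximum principle, $P\equiv k$ and $M\equiv0$ in $\Omega$. So $Y=\frac kd(x-x_0)$ in $\Omega$ for some $x_0$. Since $Y=0$ on $\pd\Omega$, we get $\Omega=\R^d\sm\{x_0\}$. The definition of $P$ now gives $g=g_k(\cdot-x_0)$.

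Suppose next that the supremum is attained at a critical point $x_0$. Then $g(x_0)=g_k(0)$ and $b|\nabla g|^p\le k(g-g(x_0))$, and equality holds here for $g_k(\cdot-x_0)$. This bounds the Lipschitz constant of $(g-g(x_0))^{1/p'}$ and yields $g\le g_k(\cdot-x_0)$. Thus $w\ge W:=g_k(\cdot-x_0)^{-\theta}$, with equality at $x_0$, and $-\pl(w)\ge-\pl(W)$.

If $w\ge W+\delta$ on $S_1(x_0)$ for some $\delta>0$, then weak comparison would give the same inequality at $x_0$. Hence $w$ touches $W$ at a point of $S_1(x_0)$. At that point $\nabla g\ne0$ and $P=k$, so the first case applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entire}]
Now $g\ge g(0)=1$. Let $\Sigma:=\{(\theta|\nabla g|)^p>2\}$. We claim that
\begin{equation}\label{eq:supP}
\sup_{\R^d}P=\sup_{\R^d\sm\Sigma}P .
\end{equation}
Fix a small $\ve\in(0,p-1)$, and put $h:=\log P-\ve\log g$. By \eqref{eq:bochner}, on $\Sigma$ we have
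\[
|\nabla g|^{2-p}\mathcal Lh\ge(c\ve-C\ve^2)|\nabla\log g|^2-C|\nabla h|^2 .
\]
To estimate the first order terms of $\mathcal L$, write $\mathbf A=|\nabla g|^{p-2}I+(p-2)|\nabla g|^{-2}\,Y\otimes\nabla g$. Second derivatives of $g$ enter $\diver\mathbf A$ only through $\diver Y=P$ and $\nabla|\nabla g|$. On $\Sigma$ we have $gP\asymp|\nabla g|^p$ and $|\nabla\log|\nabla g||\le C|\nabla\log(gP)|$. Hence
\[
|\diver\mathbf A|\le C|\nabla g|^{p-2}\big(|\nabla h|+|\nabla\log g|\big).
\]
By Young's inequality, for small $\ve$ we obtain
\begin{equation}\label{eq:h}
\tr(aD^2h)\ge\frac{c\ve}2|\nabla\log g|^2-C_\ve|\nabla h|^2\qquad\mbox{on }\Sigma .
\end{equation}

Let $\eta:=1-|x|^2/R^2$ with $R\geq 1$, and let $x_R$ maximize $\eta^pPg^{-\ve}$ in $B_R$. Suppose that $x_R\in\Sigma$. At $x_R$ we have $|\nabla h|\le C/(R\eta)$ and $\tr(aD^2h)\le C/(R\eta)^2$. So $|\nabla\log g|\le C_\ve/(R\eta)$ by \eqref{eq:h}. Comparison with $\Gamma$ gives $w\ge c(1+|x|)^{-\alpha}$, that is, $g\le CR^{p'}$ in $B_R$. Therefore, at $x_R$,
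\[
\eta^pPg^{-\ve}\le C\eta^p|\nabla\log g|^p\,g^{p-1-\ve}\le C_\ve R^{-\ve p'} .
\]
For large $R$ this is less than the value $P(0)$ at the origin. So $x_R\notin\Sigma$ for large $R$, and $\eta^pPg^{-\ve}\le\sup_{\R^d\sm\Sigma}P$ in $B_R$. Letting $R\to\infty$ and then $\ve\to0$ proves \eqref{eq:supP}.

Outside $\Sigma$ we have $P\le C/g$. So $k:=\sup P$ is finite, and it is approached along a sequence $\{x_j\}$ on which $g$ is bounded. By (P1) and (P2), a subsequence of $w(x_j+\cdot)$ converges in $C^1_{\rm loc}$ to a positive entire solution $\tilde w\le1$ whose function $P$ attains its supremum $k$. By Lemma~\ref{lem:max}, $\tilde w$ is a translate of $g_k^{-\theta}$. Hence $g_k(0)\ge1$, that is, $k\le\theta^{1-p}$.

For $w$ itself, $P(0)=\theta^{1-p}$. So its function $P$ attains the supremum $k=\theta^{1-p}$. By Lemma~\ref{lem:max}, $w$ is a translate of $U$, and $w(0)=1$ gives $w=U$.
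\end{proof}

\end{document}
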